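\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Hgr}{\mathrm{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\oo}{{\circ}}
\newcommand{\xx}{{\bullet}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\inte}{\operatorname{int}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Link Packings and Parametrized Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the order of growth in Freedman's link packing problem: how many mutually split copies of a link fit in the unit cube, if the components of each copy must stay a distance $\eps$ apart? Earlier upper bounds rely on Milnor invariants, and do not decide whether the number is finite for a general non-split link. We prove that it is at most $\exp(C\eps^{-3})$, with $C$ absolute, unless the link is completely split. This matches the lower bound of Manin and Portnoy. The proof counts levelset features of a surface that separates the components. We obtain the same order of growth when the copies are only split in pairs, and we give upper bounds for thick knots and for links of codimension two in higher dimensions.
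\end{abstract}

%-----------------------------------------------------------------
\section{Introduction}

Many theorems of quantitative topology say that a topological phenomenon needs room. The usual proof assigns a definite volume to each occurrence of the phenomenon, and concludes that few occurrences fit in a bounded region. Freedman~\cite{Freedman} proposed a packing problem for links in which this reasoning is unavailable. The objects being packed may lie arbitrarily close together, and their lengths and curvatures are unrestricted. It is not clear at the outset that anything prevents us from packing infinitely many.

Our purpose is to solve this problem for every link, up to the constant in the exponent. We phrase the argument in terms of the parametrized homology of Carlsson, de~Silva, Kali\v{s}nik and Morozov~\cite{CdSKM}, which extracts finite counts from functions with no useful regularity.

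\medskip
Here is the problem. Links are smooth; balls and spheres are piecewise-linear (PL). A link is \emph{split} if some sphere in its complement has components of the link on both sides. It is \emph{completely split} if its components lie in disjoint balls.

\begin{definition}\label{def:packing}
An \emph{$\eps$-packing} of a link $L$ is a collection of links $L_1,\dots,L_n\subset[0,1]^3$, each isotopic to~$L$, such that:
\begin{itemize}
\item[(a)] distinct components of the same $L_i$ are at distance at least $\eps$;
\item[(b)] the $L_i$ lie in the interiors of disjoint balls in $\RR^3$.
\end{itemize}
The \emph{packing number} $n_L(\eps)$ is the supremum of the possible values of~$n$.
\end{definition}

Without (a) we could use tiny copies of $L$, and without (b) we could use parallel copies. Note that (b) is purely topological: the balls may be as thin and convoluted as we please. A satisfactory upper bound on $n_L(\eps)$ would:
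\begin{itemize}
\item apply to every link whose packing number is finite;
\item have the correct order of growth as $\eps\to0$;
\item be independent of the link type.
\end{itemize}
The next three examples describe what is known.

\begin{example}[linking numbers]
Let $L$ be the Hopf link. Freedman~\cite{Freedman} thickens the two components of each copy to disjoint unions of grid cubes, and records these sets together with the mod~2 homology classes of the components inside them. There are $\exp(O(\eps^{-3}))$ possible records. Two copies with the same record would link each other, so this also bounds $n_L(\eps)$. The argument needs a nonzero linking number.
\end{example}

\begin{example}[Milnor invariants]
Using finite quotients of Milnor's link groups~\cite{Milnor}, Freedman obtains larger bounds for all homotopically essential links, such as the Borromean rings. Manin and Portnoy~\cite{MP} improve and generalize these bounds. Freedman leaves open the homotopically trivial links, of which the Whitehead link is the simplest non-split instance. Some of these are invisible to all Milnor invariants: a nontrivial knot together with its $0$-framed parallel is a non-split boundary link. To our knowledge, every previous upper bound rests on Milnor invariants, and the finiteness of $n_L(\eps)$ has remained open in general.
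\end{example}

\begin{example}[exponential packings]
One might expect the true packing number to be polynomial in $1/\eps$. It is not. Manin and Portnoy~\cite{MP} prove that for every link $L$ there is a constant $c_L>0$ such that
\begin{equation}\label{eq:lower}
n_L(\eps)\geq\exp(c_L\,\eps^{-3})
\end{equation}
for all sufficiently small $\eps$.
\end{example}

The first two examples attach an invariant to each link. We attach invariants to a surface instead. Condition~(a) places a surface between the components of each copy. Condition~(b) provides a real-valued function whose levelsets separate the copies, and we restrict this function to the surface. Each copy forces a homological feature of the surface to appear between its own two levels, and these features add up. The outcome (Theorem~\ref{thm:main}) is that
\[
n_L(\eps)\leq\exp(C\eps^{-3})\qquad\text{unless $L$ is completely split,}
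\]
with an absolute constant $C$. Completely split links have infinite packing number for small~$\eps$, so all three requirements are met.

Our presentation follows~\cite{CdSKM}: features are counted by multiplicities in a zigzag diagram of fixed size, and the counts are added using Mayer--Vietoris diamonds. Finiteness comes from interposing a levelset of a PL approximation, which resembles an argument in that paper. The pigeonhole argument over a grid, and the use of finite quotients, are Freedman's. The principle that only boundedly many disjoint regions can each contain some topology goes back to Kneser~\cite{Kneser}. Locating the genus of a surface in a region of space is also central to Pardon's work on knot distortion~\cite{Pardon}.

\subsection*{Outline}
Section~\ref{sec:tools} recalls what we need about zigzag modules.

Section~\ref{sec:packings} treats links in $\RR^3$. We define two counts of features in Section~\ref{sec:counts}, and establish their additivity and finiteness properties in Sections \ref{sec:additivity} and~\ref{sec:finiteness}. Section~\ref{sec:number} uses the first count to bound the packing number. Section~\ref{sec:pairwise} uses the second, in a finite covering space, to obtain a bound of the same order when the copies are only split in pairs.

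Section~\ref{sec:higher} replaces homology by the fundamental group, which extends the upper bound to knots and to higher dimensions.

%-----------------------------------------------------------------
\section{Algebraic Tools}\label{sec:tools}

All vector spaces are finite-dimensional over $\mathbb{Q}$. We write $\Hgr_k$ for singular homology with rational coefficients, and $b_k$ for its dimension.

\subsection{Zigzag modules}
A \emph{zigzag module} $\VV$ is a finite sequence of vector spaces in which each consecutive pair is joined by a linear map, pointing either way. By Gabriel's theorem, $\VV$ is a direct sum of interval modules, and the multiplicity of each interval is well defined~\cite{CdS}. We draw an interval as a row of nodes, filled on its support. Thus $\langle\oo\xx\xx\oo\oo\mid\VV\rangle$ is the multiplicity of $[2,3]$ in a module of length five.

Two multiplicities have simple descriptions, as one checks on interval modules:
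\begin{align}
\langle\oo\xx\oo\mid U\xrightarrow{i}V\xleftarrow{j}W\rangle&=\dim V/(\Img i+\Img j),\label{eq:coker}\\
\langle\oo\xx\oo\mid U\xleftarrow{i}V\xrightarrow{j}W\rangle&=\dim(\Ker i\cap\Ker j).\label{eq:ker}
\end{align}

\subsection{Restriction and diamonds}
We use two rules from~\cite{CdS}, in the form given in \cite[Section~2.2]{CdSKM}. A module may be \emph{restricted} by deleting a node at either end, or by deleting a node between two maps with the same direction and composing those maps.

\begin{theorem}[Restriction Principle]
The multiplicity of an interval in a restriction of $\VV$ is the sum of the multiplicities in $\VV$ of the intervals that restrict to it. \qed
\end{theorem}

\begin{theorem}[Diamond Principle]
Consider two zigzag modules
\[
\VV^-:\ V_1\to V_2\leftarrow V_3^-\to V_4\leftarrow V_5,
\qquad
\VV^+:\ V_1\to V_2\to V_3^+\leftarrow V_4\leftarrow V_5
\]
with the same outer maps. Suppose that $V_3^-\to V_2\oplus V_4\to V_3^+$ is exact, the second map being the difference of the two given maps. Then
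\[
\langle\oo\xx\oo\oo\oo\mid\VV^-\rangle=\langle\oo\xx\xx\oo\oo\mid\VV^+\rangle,
\qquad
\langle\oo\oo\oo\xx\oo\mid\VV^-\rangle=\langle\oo\oo\xx\xx\oo\mid\VV^+\rangle. \qed
\]
\end{theorem}

%-----------------------------------------------------------------
\section{Link Packings}\label{sec:packings}

\subsection{Two counts}\label{sec:counts}
Following~\cite{CdSKM}, an \emph{$\RR$-space} is a pair $\XX=(X,f)$ with $f\colon X\to\RR$ continuous. We write
\[
\XX_a^b=f^{-1}[a,b],\qquad \XX^a=f^{-1}(-\infty,a],\qquad \XX_a=f^{-1}[a,+\infty).
\]
For $a<b$, define
\begin{align*}
\nu_k(\XX;a,b)&=\langle\oo\xx\oo\mid\Hgr_k(\XX_a^a)\to\Hgr_k(\XX_a^b)\leftarrow\Hgr_k(\XX_b^b)\rangle,\\
\kappa_k(\XX;a)&=\langle\oo\xx\oo\mid\Hgr_k(\XX^a)\leftarrow\Hgr_k(\XX_a^a)\to\Hgr_k(\XX_a)\rangle.
\end{align*}
The first counts features confined between the levels $a$ and~$b$. The second counts features of the level $a$ that are killed on both sides.

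\begin{example}\label{ex:genus}
Let $X$ be a closed orientable PL surface, let $f$ be PL, and let $a<b$ be generic. Then $\XX_a^b$ is a compact surface with boundary $\XX_a^a\cup\XX_b^b$. By \eqref{eq:coker}, $\nu_1(\XX;a,b)$ is twice the sum of the genera of its components.
\end{example}

\begin{remark}
The levelset barcode of a PL function has four types of bar~\cite{CdSM,CdSKM}. At generic levels, $\nu_k$ counts the closed bars of degree $k$ and the open bars of degree $k-1$ that lie inside $(a,b)$, and $\kappa_k$ counts the open bars of degree $k$ that contain~$a$. We will not need this description, but it explains the choice of counts. In a packing we have no control over the two half-open types, and neither count sees them.
\end{remark}

\subsection{Additivity}\label{sec:additivity}
Features confined to different slabs are different features.

\begin{proposition}\label{prop:add}
Let $X$ be a compact polyhedron and let $f$ be PL. For any $t_0<\dots<t_n$,
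\[
\sum_{i=1}^n\nu_k(\XX;t_{i-1},t_i)\leq b_k(X).
\]
\end{proposition}

\begin{proof}
Let $a<b<c$, and let $\VV^-$ and $\VV^+$ be obtained by applying $\Hgr_k$ to
\[
\XX_a^a\to\XX_a^b\leftarrow\XX_b^b\to\XX_b^c\leftarrow\XX_c^c
\qquad\text{and}\qquad
\XX_a^a\to\XX_a^b\to\XX_a^c\leftarrow\XX_b^c\leftarrow\XX_c^c.
\]
These spaces are subpolyhedra of $X$, so the Mayer--Vietoris theorem gives the exactness required by the Diamond Principle. Therefore
\begin{align*}
\nu_k(\XX;a,b)+\nu_k(\XX;b,c)
&=\langle\oo\xx\oo\oo\oo\mid\VV^-\rangle+\langle\oo\oo\oo\xx\oo\mid\VV^-\rangle\\
&=\langle\oo\xx\xx\oo\oo\mid\VV^+\rangle+\langle\oo\oo\xx\xx\oo\mid\VV^+\rangle\\
&\leq\nu_k(\XX;a,c).
\end{align*}
The first line restricts $\VV^-$ to its first three and its last three nodes. The second is the Diamond Principle. The third restricts $\VV^+$ to its nodes $1,3,5$.

Choose $a<t_0$ below the minimum of $f$, and $c>t_n$ above the maximum. By induction, the sum in the proposition is at most $\nu_k(\XX;a,c)$, which equals $b_k(X)$.
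\end{proof}

The second count is also bounded by the homology of the total space. We need this only in degree zero.

\begin{lemma}\label{lem:kappa}
Suppose that $X$ is path-connected, that $\XX_a^a$ has a bicollar whose halves lie in $\XX^a$ and $\XX_a$, and that the Betti numbers below are finite. Then
\[
\kappa_0(\XX;a)=b_0(\XX_a^a)-b_0(\XX^a)-b_0(\XX_a)+1
\qquad\text{and}\qquad
0\leq\kappa_0(\XX;a)\leq b_1(X).
\]
\end{lemma}

\begin{proof}
The Mayer--Vietoris sequence ends with
\[
\Hgr_1(X)\to\Hgr_0(\XX_a^a)\to\Hgr_0(\XX^a)\oplus\Hgr_0(\XX_a)\to\Hgr_0(X)\to0.
\]
By \eqref{eq:ker}, $\kappa_0(\XX;a)$ is the dimension of the kernel of the second map. Both statements follow by exactness.
\end{proof}

\subsection{Finiteness}\label{sec:finiteness}
To apply these bounds we need a space of controlled complexity. We find one by replacing the distance function from a set with a PL function, as in \cite[Section~3.4]{CdSKM}, and keeping track of the number of possibilities. We work in $\RR^d$, since Section~\ref{sec:higher} needs the general case.

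Fix $0<\eps\leq1$, and let $N$ be the least integer greater than $2\sqrt d/\eps$. Divide $\RR^d$ into grid cubes of side $1/N$, and triangulate them in the standard way without new vertices. Every simplex has diameter less than $\eps/2$. Let $M$ be the number of simplices, of all dimensions, with a vertex in $[-1/N,1+1/N]^d$. Then
\[
M\leq C_d\,\eps^{-d}
\]
for a constant $C_d$ depending only on~$d$.

Given a nonempty set $A\subseteq[0,1]^d$, give the value $-1$ to every vertex of every simplex that meets $A$, and the value $+1$ to all other vertices. Extend linearly over simplices to obtain $\phi\colon\RR^d\to[-1,1]$. We call
\[
\Sigma=\phi^{-1}(0)
\]
the \emph{wall} of~$A$. Its \emph{inside} is $\{\phi<0\}$ and its \emph{outside} is $\{\phi>0\}$. Two sets \emph{have the same wall} if they give the same function~$\phi$.

\begin{lemma}\label{lem:walls}
There are at most $2^M$ walls. Each is a closed two-sided PL hypersurface, and is a cell complex with at most $M$ cells. The set $A$ lies inside its wall, and every point at distance at least $\eps$ from $A$ lies outside it.
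\end{lemma}

\begin{proof}
The function $\phi$ is determined by its negative vertices, which lie in $[-1/N,1+1/N]^d$. Since $\phi$ vanishes at no vertex, $\Sigma$ is a two-sided PL hypersurface. It has one convex cell for each simplex with vertices of both signs.

We have $\phi=-1$ on $A$. If $\phi(x)\leq0$, then $x$ shares a simplex with a negative vertex, which in turn shares a simplex with a point of~$A$. So $x$ is at distance less than $\eps$ from~$A$.
\end{proof}

\subsection{The packing number}\label{sec:number}
Our first bound uses very little about links, so we state it for compact sets.

\begin{definition}
A pair $(A,B)$ of disjoint compact subsets of $\RR^3$ is \emph{entangled} if there are points $x\in A$ and $y\in B$ that lie on the same side of every sphere disjoint from $A\cup B$.
\end{definition}

Any division of a non-split link into two nonempty sublinks is an entangled pair.

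\begin{proposition}\label{prop:wall}
Let $(A_1,B_1),\dots,(A_n,B_n)$ be entangled pairs lying in the interiors of disjoint balls. Suppose that a single wall $\Sigma$ has every $A_i$ inside it and every $B_i$ outside it. Then $2n\leq b_1(\Sigma)$.
\end{proposition}

\begin{proof}
By the PL disc theorem~\cite{RS}, some PL homeomorphism $h$ of $\RR^3$ carries the balls to disjoint cubes arranged along the vertical axis. Let $g$ be the third coordinate of~$h$. Choose generic levels $t_0<\dots<t_n$ such that $A_i\cup B_i$ lies in the interior of the slab
\[
Z_i=g^{-1}[t_{i-1},t_i]\cong\RR^2\times[0,1].
\]
We apply Proposition~\ref{prop:add} to the $\RR$-space $(\Sigma,g)$. By Example~\ref{ex:genus}, it is enough to show that each surface $\Sigma\cap Z_i$ has a component of positive genus.

Suppose that all components of $\Sigma\cap Z_i$ have genus zero. The boundary circles lie in the two planes bounding $Z_i$, and each bounds a disc in its plane. Any two of these discs are disjoint or nested. Push their interiors out of $Z_i$, moving each disc farther than the discs it contains, so that they become disjoint. Capping $\Sigma\cap Z_i$ with them gives a family of disjoint spheres. The union of these spheres agrees with $\Sigma$ in $\inte Z_i$, and so it misses $A_i\cup B_i$.

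Let $x\in A_i$ and $y\in B_i$ be as in the definition of entanglement. Join them by a generic path in $\inte Z_i$. This path starts inside $\Sigma$ and ends outside, so it crosses $\Sigma$ an odd number of times. It therefore crosses one of the spheres an odd number of times. That sphere separates $x$ from $y$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:pairs}
Let $0<\eps\leq1$. Consider $n$ entangled pairs $(A_i,B_i)$ in $[0,1]^3$, lying in the interiors of disjoint balls, with $A_i$ at distance at least $\eps$ from $B_i$ for each~$i$. Then
\[
n\leq M\,2^{M-1}\leq\exp(C\eps^{-3}),
\]
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Sort the pairs according to the wall of~$A_i$. By Lemma~\ref{lem:walls} there are at most $2^M$ classes, the pairs in each class satisfy the hypothesis of Proposition~\ref{prop:wall}, and each wall has $b_1(\Sigma)\leq M$.
\end{proof}

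\begin{theorem}[Order of the packing number]\label{thm:main}
If $L$ is completely split, then $n_L(\eps)=\infty$ for all sufficiently small~$\eps$. For every other link and all sufficiently small $\eps$,
\[
\exp(c_L\,\eps^{-3})\leq n_L(\eps)\leq\exp(C\eps^{-3}),
\]
where $c_L>0$ and $C$ is absolute. The upper bound holds for all $0<\eps\leq1$.
\end{theorem}

\begin{proof}
Let $L$ be completely split, with $m$ components. For small $\eps$ we can choose $m$ cubes in $[0,1]^3$ at mutual distance at least~$\eps$. In the $j$th cube, place $n$ copies of the $j$th component in disjoint small balls. For each $i\leq n$, join the $i$th balls of the different cubes by a tree of thin tubes, keeping different trees disjoint. This is an $\eps$-packing, and $n$ is arbitrary.

Otherwise, splitting $L$ repeatedly along spheres produces a non-split sublink with at least two components. Divide this sublink into two nonempty parts. In an $\eps$-packing, the corresponding parts of the $L_i$ satisfy the hypotheses of Theorem~\ref{thm:pairs}. This proves the upper bound. The lower bound is \eqref{eq:lower}.
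\end{proof}

\begin{remark}
The upper bound allows the $L_i$ to have different link types. For non-split links, it needs only one component of each copy to keep its distance from the others.
\end{remark}

\subsection{Pairwise split packings}\label{sec:pairwise}
The argument for the Hopf link compares just two copies at a time. This suggests weakening Definition~\ref{def:packing}(b) to:
\begin{itemize}
\item[(b$'$)] of any two copies, one lies in the interior of a ball that is disjoint from the other.
\end{itemize}
Let $n'_L(\eps)\geq n_L(\eps)$ be the resulting packing number. Three or more copies may now be linked in a Brunnian fashion, so the function $g$ used above need not exist. We turn to the second count, which we evaluate in a finite covering space.

The \emph{group} of a link is the fundamental group of its complement.

\begin{lemma}\label{lem:quotient}
Let $\Gamma$ be the group of a non-split link with at least two components. There is a surjection $\rho\colon\Gamma\to G$ onto a finite group such that the image of every meridian has order at least $3$, and
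\[
b_1(\Ker\rho)\leq|G|/3.
\]
\end{lemma}

\begin{proof}
The exterior of the link in $S^3$ is a compact irreducible $3$-manifold with nonempty toroidal boundary, and in particular is Haken. We use three theorems about it.
\begin{itemize}
\item Its fundamental group $\Gamma$ is residually finite (Hempel~\cite{Hempel}).
\item Its first $L^2$-Betti number is zero (Lott and L\"uck~\cite{LL}).
\item For any descending sequence of finite-index normal subgroups $\Gamma_j$ with trivial intersection, $b_1(\Gamma_j)/[\Gamma:\Gamma_j]$ converges to that $L^2$-Betti number (L\"uck~\cite{Luck}).
\end{itemize}
Choose such a sequence inside the kernel of a homomorphism $\Gamma\to\mathbb{Z}/3$ that is nonzero on every meridian. Take $G=\Gamma/\Gamma_j$ with $j$ large.
\end{proof}

A \emph{$G$-cover} is a principal $G$-bundle. The lemma provides a connected $G$-cover of the link complement with little homology. We now show that such a cover cannot be trivial along a surface that separates the components.

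\begin{proposition}\label{prop:nontrivial}
Let $L$ and $\rho$ be as in Lemma~\ref{lem:quotient}, and let $D$ be a ball containing $L$ in its interior. Let $\Sigma$ be a wall that is disjoint from $L$, transverse to $\partial D$, and has components of $L$ on both sides. Then the $G$-cover defined by $\rho$ is nontrivial over $\Sigma\cap D$.
\end{proposition}

\begin{proof}
Let $\phi$ be the function defining $\Sigma$, and let $\XX=(D\setminus L,\phi)$. The space $D\setminus L$ has fundamental group~$\Gamma$. Let $\widetilde\XX$ be its $G$-cover, equipped with the lift of~$\phi$. This cover is connected, and its first Betti number is $b_1(\Ker\rho)$.

Put $v=b_0(\XX^0)+b_0(\XX_0)$. Applied to $\XX$, Lemma~\ref{lem:kappa} gives $b_0(\Sigma\cap D)\geq v-1$. If the cover is trivial over $\Sigma\cap D$, then
\[
b_0(\widetilde\XX_0^0)\geq|G|\,(v-1).
\]
The preimage of a component $Y$ of $\XX^0$ or $\XX_0$ has $[G:\rho(\pi_1Y)]$ components. This number is at most $|G|$. It is at most $|G|/3$ if $Y$ contains a meridian, which happens for at least one $Y$ on each side of the wall. Hence
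\[
b_0(\widetilde\XX^0)+b_0(\widetilde\XX_0)\leq|G|\,(v-2)+\tfrac23|G|.
\]
Applied to $\widetilde\XX$, Lemma~\ref{lem:kappa} now gives
\[
b_1(\Ker\rho)\geq\kappa_0(\widetilde\XX;0)\geq\tfrac13|G|+1,
\]
contrary to the choice of~$\rho$.
\end{proof}

\begin{theorem}[Pairwise split packings]\label{thm:pairwise}
If $L$ is not completely split, there is a constant $C_L$ such that $n'_L(\eps)\leq\exp(C_L\,\eps^{-3})$ for all $0<\eps\leq1$.
\end{theorem}

\begin{proof}
Passing to a sublink, we may assume that $L$ is non-split with at least two components. Choose $\rho$ and $G$ by Lemma~\ref{lem:quotient}. Each copy $L_i$ then has a $G$-cover $P_i$ of its complement. Let $\Sigma_i$ be the wall of one component of~$L_i$. The other components of $L_i$ lie outside $\Sigma_i$, by condition~(a).

Record $\Sigma_i$ together with the isomorphism class of $P_i$ over $\Sigma_i$. A complex with at most $M$ edges has at most $|G|^M$ isomorphism classes of $G$-covers, so there are at most $(2|G|)^M$ records. It suffices to show that different copies have different records.

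Suppose that $L_i$ and $L_j$ have the same wall $\Sigma$, and that $P_i$ and $P_j$ are isomorphic over it. By (b$'$), we may assume that $L_i$ lies in the interior of a ball $D$ disjoint from~$L_j$. Move $D$ slightly to make $\partial D$ transverse to~$\Sigma$. The cover $P_j$ is defined over all of $D$, so it is trivial there. Hence $P_i$ is trivial over $\Sigma\cap D$. This contradicts Proposition~\ref{prop:nontrivial}.
\end{proof}

By \eqref{eq:lower}, this order of growth is also sharp. The proof does not give a constant independent of~$L$.

%-----------------------------------------------------------------
\section{Knots and higher dimensions}\label{sec:higher}

In this section $d\geq3$, and a \emph{link} is a nonempty closed smooth submanifold of $\RR^d$ of codimension two. Its group is normally generated by meridians.

The proof of Proposition~\ref{prop:wall} used the classification of surfaces. In higher dimensions we count the slabs in which the wall carries part of the fundamental group. The role of additivity is played by Grushko's theorem: the minimal number of generators of a free product is the sum of those of its factors~\cite{SW}. We use it through the following standard consequence of van Kampen's theorem.

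\begin{lemma}\label{lem:free}
Let a connected space $X$ be cut, along finitely many disjoint connected bicollared subspaces, into connected pieces $Y_1,\dots,Y_s$. Suppose that we have surjections $\pi_1Y_j\to B_j$ that kill all loops in the cutting subspaces. Then they combine to give a surjection
\[
\pi_1X\to B_1*\dots*B_s*F
\]
with $F$ free. If each $B_j$ is the image of $\pi_1Y_j$ in $\pi_1X$, this is an isomorphism.
\end{lemma}

\begin{proof}
Choose a spanning tree in the dual graph of the decomposition, and let $F$ be free on the remaining edges. Then $\pi_1X$ is the quotient of $\pi_1Y_1*\dots*\pi_1Y_s*F$ by relations that equate the two images of each loop in a cutting subspace, up to conjugation. Both sides of each relation die in $B_1*\dots*B_s*F$, which gives the surjection. In the last case there is an evident homomorphism back to $\pi_1X$, and the composite is the identity of $\pi_1X$.
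\end{proof}

\begin{proposition}\label{prop:higher}
Let $L_1,\dots,L_n$ be links in the interiors of disjoint balls, all disjoint from a wall~$\Sigma$. With at most $M$ exceptions, each $L_i$ has the following property. Its components can be divided into classes, and its group can be written as a free product with one factor for each class, so that:
\begin{itemize}
\item each class lies on one side of $\Sigma$, and its meridians are conjugate into its factor;
\item each factor is the image of $\pi_1Y$ for some connected $Y\subset\RR^d\setminus L_i$ that lies in the closure of the same side of $\Sigma$ as its class.
\end{itemize}
\end{proposition}

\begin{proof}
As in Proposition~\ref{prop:wall}, choose slabs $Z_i$ with $L_i\subset\inte Z_i$ and with boundaries transverse to~$\Sigma$. This time let the first and last be unbounded on their outer sides, so that the slabs cover $\RR^d$. The group $\Gamma_i$ of $L_i$ is the fundamental group of $X_i=Z_i\setminus L_i$.

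The boundaries of the slabs cut $\Sigma$ into connected pieces. For a piece $W\subset Z_i$, let $A_W$ be the image of $\pi_1W$ in~$\Gamma_i$. Each boundary component of a slab is homeomorphic to $\RR^{d-1}$ and misses the links, so loops in the cutting subspaces die in the groups~$A_W$. By Lemma~\ref{lem:free}, the fundamental group of each component of $\Sigma$ surjects onto the free product of the $A_W$ for its pieces. The components of $\Sigma$ together need at most $M$ generators. By Grushko's theorem, at most $M$ of the groups $A_W$ are nontrivial.

Consider an index $i$ for which all $A_W$ with $W\subset Z_i$ are trivial. Cut $X_i$ along $\Sigma\cap Z_i$ into connected pieces~$Y_j$, and let $B_j$ be the image of $\pi_1Y_j$ in $\Gamma_i$. By Lemma~\ref{lem:free},
\[
\Gamma_i\cong B_1*\dots*B_s*F.
\]
Each component of $L_i$ has a punctured neighborhood in exactly one $Y_j$, and its meridian is conjugate into~$B_j$. This defines the classes. Since meridians normally generate $\Gamma_i$, the group $F$ is trivial, and so is every $B_j$ that corresponds to no class.
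\end{proof}

Write $U_\eps(L)$ for the open $\eps$-neighborhood of~$L$.

\begin{theorem}\label{thm:higher}
Let $0<\eps\leq1$, and let $L_1,\dots,L_n\subset[0,1]^d$ be links in the interiors of disjoint balls. Suppose that each $L=L_i$ satisfies one of the following conditions:

\smallskip
(i) $L=L^-\sqcup L^+$, where $L^-$ and $L^+$ are links at distance at least $\eps$, and the group of $L$ is not isomorphic to the free product of their groups.

\smallskip
(ii) $L$ is connected, and $\pi_1(U_\eps(L)\setminus L)\to\pi_1(\RR^d\setminus L)$ is not surjective.

\smallskip\noindent
Then $n\leq M2^M\leq\exp(2C_d\,\eps^{-d})$.
\end{theorem}

\begin{proof}
Assign to each link the wall of $L^-$ in case~(i), or the wall of $L$ in case~(ii). By Lemma~\ref{lem:walls} and Proposition~\ref{prop:higher}, it is enough to show that no such link has the property described in that proposition. Suppose that $L$ has it, and let $\Gamma$ be its group.

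In case (ii) there is one class, so $\Gamma$ is the image of $\pi_1Y$ for a single set~$Y$. By Lemma~\ref{lem:walls}, $Y\subset U_\eps(L)\setminus L$. This contradicts the hypothesis.

In case (i), collect the factors according to the side of the wall. This gives $\Gamma=B^-*B^+$, with the meridians of $L^\pm$ conjugate into $B^\pm$. The retraction $\Gamma\to B^+$ kills the meridians of $L^-$, so $B^+$ is normally generated by conjugates of the meridians of~$L^+$. Thus killing $B^+$ is the same as killing the meridians of $L^+$, and $B^-$ is isomorphic to the group of~$L^-$. Likewise $B^+$ is isomorphic to the group of~$L^+$. This again contradicts the hypothesis.
\end{proof}

\begin{example}
Let $K\subset\RR^3$ be a nontrivial knot, and suppose that $U_\eps(K)$ lies in a solid torus with core~$K$. The image in (ii) is then abelian, and the knot group is not. So at most $\exp(O(\eps^{-3}))$ such thick knots, of any types, can be packed in the unit cube in disjoint balls, however much their neighborhoods overlap.
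\end{example}

\begin{example}
Place a non-split classical link $L^-\sqcup L^+$ in an open half-space of $\RR^3$, and spin it about the boundary plane to obtain a link in $\RR^d$, $d\geq4$. Spinning preserves the groups of the link and of its sublinks. The group of a non-split classical link is not a nontrivial free product \cite[Theorem~7.1]{HempelBook}. Hence (i) applies to every copy of the spun link whose two parts are $\eps$ apart.
\end{example}

For $d\geq4$ this is not a complete classification. Theorem~\ref{thm:higher} says nothing about non-split links whose groups do split, and we claim no matching lower bound.

%-----------------------------------------------------------------
\end{document}
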